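\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\csp}{\operatorname{CSP}}
\newcommand{\pcsp}{\operatorname{CSP}^{\mathrm{prop}}}
\newcommand{\inv}{\operatorname{Inv}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\sig}{\operatorname{Sig}}
\newcommand{\con}{\operatorname{Con}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{Weak Near-Unanimity Operations are Tractable\\ for Constraints Given by Propagators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A propagator for a relation is a black box that tells whether the relation has a tuple with entries in prescribed sets. We show that constraints of arbitrary arity, invariant under a fixed weak near-unanimity operation on a finite set, can be solved in polynomial time with access to their propagators only. For an idempotent algebra with no such term operation, exponentially many queries are needed. Hence the dichotomy for the constraint satisfaction problem (CSP) holds, over every finite domain, for constraints given by automata, decision diagrams, grammars or decomposable circuits.
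\end{abstract}

\section{Introduction}

An instance of the constraint satisfaction problem asks for values of some variables such that prescribed tuples of them lie in prescribed relations. For relations taken from a fixed language $\Gamma$ on a finite domain, the complexity of this question is known. Bulatov~\cite{Bul} and Zhuk~\cite{Z20} proved that $\csp(\Gamma)$ is in P if $\Gamma$ is invariant under a weak near-unanimity (WNU) operation. It is NP-complete otherwise~\cite{BJK,MM}. The theorem extends to infinite languages~\cite{Bul,Z18}, provided that each relation in the input is written as the list of its tuples.

This proviso excludes most of the long constraints that one meets. A parity equation or a Horn clause on $n$ variables has exponentially many tuples. Such constraints are given by a formula, an automaton or a diagram, or just by a routine that removes unsupported values. It is then natural to ask whether the dichotomy survives when the relations are given succinctly.

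So far the question has been treated one class at a time. Chen and Grohe~\cite{CG} studied decision diagrams and a generalized disjunctive normal form, and carried some of the classical tractable cases over to them. Bulatov, Gong, Khoussainov and Wang~\cite{BGKW} studied constraints given by finite automata. They obtained a dichotomy on the Boolean domain, and left open even the Mal'tsev case on larger domains. Kalampakas~\cite{Kal} has since treated automatic constraints with few subpowers. We know of no result that covers all WNU operations for any of these encodings.

In this paper we settle the question for all of them at once. We assume only that each constraint, taken alone, can be tested for satisfiability when its variables are confined to given sets of values. We prove that a common WNU operation then makes their conjunction solvable in polynomial time.

The starting point is the idea behind Dalmau's algorithm for generalized majority-minority (GMM) operations~\cite{Dal}, which extends that of Bulatov and Dalmau for Mal'tsev operations~\cite{BD}. An invariant relation is replaced by a small subset that contains two kinds of witnesses: for the projections of low arity, and for the {\em signature}, which records where two tuples can first differ. For a GMM operation this subset generates the relation. Small generating sets exist only for algebras with few subpowers~\cite{BIMMVW,IMMVW}, so generation has to be given up. We show that, for every WNU operation, witnesses of the same two kinds generate a subrelation that satisfies {\em the same polynomial equations of bounded degree} as the whole relation, over the relevant prime fields. These witnesses can be found with a propagator. We then show that the equations, together with a bounded amount of case distinction, decide the instance.

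The second step rests on a structure theorem from Zhuk's proof of the dichotomy, quoted as Theorem~\ref{th:zhuk}. We also borrow the following ideas. Shrinking an instance by unary polynomials is due to Mar\'oti~\cite{Mar}. Our $p$-algebras are a variant of the E-minimal algebras of Hobby and McKenzie~\cite{HM}, who found their triangular form, and Mayr~\cite{Mayr} used $p$-groups to compute in such algebras. Measuring long constraints by their congruences comes from~\cite{Z18}. Algorithms that fix values and then solve linear equations appear in~\cite{OC,Z25}, and Barto, Hadek and Zhuk~\cite{BHZ} solved the CSPs of the groups $D_4$ and $\Z_{p^2}$ by equations over prime fields.

\section{Preliminaries}

Let $A$ be a finite set with $d$ elements. An operation $\varphi:A^m\to A$ {\em preserves} a relation $R$ if applying it coordinatewise to tuples of $R$ always gives a tuple of $R$. The set of relations preserved by $\varphi$ is $\inv(\varphi)$. The operation is {\em idempotent} if $\varphi(x,\dots,x)=x$, and it is a {\em WNU operation} if $m\geq 3$ and
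$$\varphi(y,x,\dots,x)=\varphi(x,y,\dots,x)=\dots=\varphi(x,\dots,x,y)\quad\text{for all }x,y\in A.$$

\begin{defi}
A {\em propagator} for $R\subseteq A^r$ is an oracle that, given sets $B_1,\dots,B_r\subseteq A$, tells whether $R\cap(B_1\times\dots\times B_r)$ is nonempty. For a set of relations $\Gamma$, the problem $\pcsp(\Gamma)$ is the following.
\begin{itemize}
\item Instance: a set $V$ of variables and a list of constraints. Each constraint consists of a tuple of variables, its {\em scope}, and a propagator for a relation in $\Gamma$.
\item Question: is there a map $V\to A$ that sends each scope into its relation?
\end{itemize}
The {\em size} of the instance is $|V|$ plus the total length of the scopes.
\end{defi}

By fixing the entries one after another, a positive answer of a propagator can be turned into a tuple with at most $dr$ further queries.

\begin{exa}{\bf (Automata and grammars)}
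Let $R$ consist of the words of length $r$ accepted by a nondeterministic automaton. A query is a reachability problem in $r+1$ copies of the set of states. For a context-free grammar it is answered by the usual dynamic programming over intervals.
\end{exa}

\begin{exa}{\bf (Decomposable circuits)}
Let $R$ be defined by a circuit with atoms $x_i\in B$, disjunctions, and conjunctions whose inputs involve disjoint sets of variables (a DNNF~\cite{Dar}). A query is answered in one pass from the atoms upwards. Lists of tuples, unions of products of sets, and read-once decision diagrams are special cases.
\end{exa}

A membership oracle would be of no use, since every relation with a single tuple is preserved by all idempotent operations. With propagators we prove:

\begin{thm}\label{th:main}
Let $\varphi$ be a WNU operation on a finite set. Then $\pcsp(\inv(\varphi))$ can be decided in polynomial time.
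\end{thm}

The hypothesis cannot be weakened, and no complexity assumption is needed to see it.

\begin{prop}\label{pr:lower}
Let $\Gamma$ be the set of relations invariant in a finite idempotent algebra that has no WNU term operation. Every deterministic algorithm for $\pcsp(\Gamma)$ makes at least $2^n$ queries on some instance with $n$ variables and two constraints.
\end{prop}

\begin{cor}\label{co:dich}
Let $\Gamma$ be any set of relations on a finite set, and let its relations be given in an encoding for which propagator queries can be answered in polynomial time. If a WNU operation preserves $\Gamma$ then $\csp(\Gamma)$ is in P. Otherwise it is NP-complete.
\end{cor}

All three are proved in Section~\ref{proof}. We first normalize the operation. Put $u(x)=\varphi(x,\dots,x)$, $N=2\cdot d!$ and $B=u^N(A)$. The map $u^N$ sends solutions to solutions with values in $B$. The operation $u^{N-1}\circ\varphi$ is an idempotent WNU on $B$ that preserves the restricted relations. So we may assume that $\varphi$ is idempotent. By~\cite[Lemma 4.7]{MM}, it then has a term operation $w$ that is a {\em special} idempotent WNU, meaning that $w(x,\dots,x,w(x,\dots,x,y))=w(x,\dots,x,y)$. We fix $w$, call its arity $m$, and let $\Pi$ be the set of primes dividing $m-1$.

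An {\em algebra} is a nonempty finite set with an idempotent $m$-ary operation, which is $w$ unless another is named. We write $\langle G\rangle$ for the subalgebra generated by $G$. An abelian group of exponent dividing $m-1$, such as $\Z_p$ with $p\in\Pi$, is an algebra under $x_1+\dots+x_m$. Its subalgebras are the cosets of subgroups. Homomorphisms into such a group always refer to this operation, and their {\em kernel} is the preimage of $0$.

Using fresh variables and equality constraints, we assume that no scope repeats a variable. So a constraint is a pair $(S,R)$ with $S\subseteq V$ and $R\subseteq A^S$. A {\em box} is a family $D=(D_v)$ of subalgebras of $A$, which we identify with their product. We write $R\cap D$ for $R\cap\prod_{v\in S}D_v$, and $\cP\cap D$ for the instance $\cP$ with domains $D_v$ and relations $R\cap D$. A subset of a product is {\em subdirect} if it projects onto every factor. A function from a product of finite sets to $\Z_p$ has {\em degree} at most $k$ if it is a sum of functions that each depend on at most $k$ coordinates.

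\section{Signatures and Representations}

Fix $p\in\Pi$. A {\em polynomial} of an algebra, with constants in $G$, is a map $x\mapsto t(x,g_1,\dots,g_l)$, where $t$ is a term and $g_i\in G$. Its {\em weight} is the number of occurrences of $x$ in $t$, modulo $p$. (A map has every weight that one of its presentations has.) Weights multiply under composition. A polynomial $e$ of a product acts coordinatewise, by maps $e_v$.

An algebra $(U,q)$ is a {\em $p$-algebra} if all its polynomials of nonzero weight are permutations. Subalgebras, quotients and finite products of $p$-algebras are clearly $p$-algebras. Signatures behave well in $p$-algebras, and the next lemma lets us reach them from anywhere.

Let $G$ be a subdirect subset of a box $D$. A {\em localization over $G$} is a polynomial $e$ of $D$, of weight $1$ and with constants in $G$, such that $e\circ e=e$ and each $U_v=e_v(D_v)$ is a $p$-algebra under the operation $q=e_v\circ w$.

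\begin{lem}\label{le:loc}
A localization $e$ over $G$ exists, and the maps $e_v$ can be computed from $G$ in polynomial time. If $B$ is a subalgebra of $\prod_{v\in S}D_v$ containing $\pr_SG$, then $e(B)\subseteq B$, and $z\circ e=z$ for every homomorphism $z:B\to\Z_p$.
\end{lem}

\begin{proof}
Start with the identity as $e$. Suppose that some $D_v$ has a polynomial $f$ of nonzero weight such that $e_v\circ f$ does not permute $U_v$. Lift the constants of $f$ to tuples of $G$, obtaining a polynomial $F$ of $D$, and replace $e$ by $(e\circ F\circ e)^{(p-1)d!}$. The new $e$ has weight $1$ and satisfies $e\circ e=e$. No set $U_u$ grows, and $U_v$ shrinks. So the process stops after at most $d$ steps per coordinate. Each step takes polynomial time, as the polynomials of the subalgebras of $A$ and their weights form a table of constant size.

A polynomial of $(U_v,q)$ is the restriction of $e_v\circ f$ for a polynomial $f$ of $D_v$ of the same weight. Hence at the end each $U_v$ is a $p$-algebra.

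The inclusion $e(B)\subseteq B$ is clear. Since $e$ has weight $1$, we have $z\circ e=z+\kappa$ for a constant $\kappa$, and $e\circ e=e$ forces $\kappa=0$.
\end{proof}

Let $R$ be a subalgebra of $A^n$. A {\em pin} $s$ is an assignment of values to some of the coordinates, and $|s|$ is their number. For $X\subseteq A^n$ let $X_s$ be the set of tuples of $X$ that agree with $s$. By idempotence $R_s$ is empty or a subalgebra. The {\em signature} of $X$ at a tuple $c$ is
$$\sig_c X=\{(i,b): \text{some }x\in X\text{ has }x_1=c_1,\dots,x_{i-1}=c_{i-1}\text{ and }x_i=b\}.$$

\begin{defi}
A subset $G\subseteq R$ is a {\em representation of $R$ of order $K$}, relative to $p$, if:
\begin{itemize}
\item[(R1)] $\pr_IG=\pr_IR$ for every set $I$ of at most $K+1$ coordinates;
\item[(R2)] for every pin $s$ with $|s|\leq K$ and $R_s\neq\emptyset$, there are a localization $e$ over $G_s$ and a tuple $c\in G\cap e(R_s)$ with $\sig_c(G\cap e(R_s))=\sig_c e(R_s)$.
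\end{itemize}
In (R2) the box is $(\pr_iR_s)_i$, in which $G_s$ is subdirect by (R1).
\end{defi}

\begin{exa}
For $A=\Z_p$ the identity is a localization, and (R2) asks for affine bases in echelon form. For $A=\{0,1\}$ with $w$ the conjunction, each $U_i$ is a single point. Here a representation need not generate $R$. The relation defined by the clauses $\neg x_{2i-1}\vee\neg x_{2i}$ has $2^{n/2}$ maximal tuples, and every generating set contains them all.
\end{exa}

The following lemma takes the place of Dalmau's generation lemma.

\begin{lem}\label{le:gen}
Let $G$ be a representation of $R$ of order $K=(d^k+1)k$, relative to $p$. Then every function $A^n\to\Z_p$ of degree at most $k$ that vanishes on $\langle G\rangle$ vanishes on $R$.
\end{lem}

\begin{proof}
Put $H=\langle G\rangle$. We first show, for $|s|\leq K$ and $R_s\neq\emptyset$:
\begin{equation}\label{eq:hom}
\text{every homomorphism $R_s\to\Z_p$ that vanishes on $H_s$ is zero.}
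\end{equation}
Take $e$ and $c$ from (R2). The set $Q=e(R_s)=R_s\cap\prod U_i$ is closed under $q=e\circ w$. Let $Q'$ be any $q$-subalgebra of $Q$ containing $c$. The maps $x\mapsto q(x,y,c,\dots,c)$ with $y\in Q'$ are bijective in each coordinate and permute $Q'$. They move $c$ to every element of $Q'$, because $y\mapsto q(c,y,c,\dots,c)$ permutes $Q'$ too. So all prefixes of length $i-1$ that occur in $Q'$ have the same number of continuations in coordinate $i$. Therefore $|Q'|$ is determined by $\sig_cQ'$, and so $G\cap Q$ generates $Q$ under $q$. As the constants of $e$ lie in $G$, we get $Q\subseteq H_s$. Now (\ref{eq:hom}) follows from $z\circ e=z$.

Next we prove the following claim by induction on $\rho$.

\smallskip\noindent
{\em Let $|s|\leq K-(\rho+1)k$ and $R_s\neq\emptyset$. For each set $T$ of at most $k$ coordinates, let $W_T$ be a space of functions on $R_s$ that depend only on $T$. Suppose that each $W_T$ has dimension at most $\rho$ and is closed under $f\mapsto f\circ g$ for all polynomials $g$ of $R_s$. Then every $f\in\sum_TW_T$ that is constant on $H_s$ is constant on $R_s$.}
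\smallskip

The lemma is the case of the empty pin, with $\rho=d^k$ and $W_T$ the space of all functions of the coordinates $T$. The case $\rho=0$ is trivial, so let $\rho\geq1$. Each $W_T$ is a module over the ring $\Lambda$ of linear combinations of polynomials of $R_s$. Let $W'_T$ be its radical and put $W'=\sum_TW'_T$. Then $W_T/W'_T$ is semisimple and $\dim W'_T\leq\rho-1$.

\medskip\noindent{\em Step 1. Reduction to one simple module.}
Let $N_1,\dots,N_r$ be the pairwise non-isomorphic simple modules that occur in the quotients $W_T/W'_T$, with $N_i$ a quotient of $W_{T_i}$. The action of a polynomial on $N_i$ depends only on its maps in the coordinates $T_i$. For $i\neq j$, some element of $\Lambda$ acts as $1$ on $N_i$ and as $0$ on $N_j$. By (R1) we can replace its constants by tuples of $H_s$ with the same entries on $T_i\cup T_j$. The product of these elements over $j\neq i$ is a combination $\varepsilon_i$ of polynomials with constants in $H_s$. It acts as $1$ on $N_i$ and as $0$ on every other $N_j$.

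Each $\varepsilon_if$ is constant on $H_s$. The function $f-\sum_i\varepsilon_if$ lies in $W'$, so it is constant on $R_s$ by induction. Thus it suffices to treat $\varepsilon_if$, which we now call $f$. Its summands lie, modulo the $W'_T$, in sums of copies of $N_i$. Consequently
\begin{equation}\label{eq:drop}
f\circ g-f\circ g'\in W'\quad\text{if the polynomials $g,g'$ agree in the coordinates $T_i$.}
\end{equation}
Subtracting a constant does not affect (\ref{eq:drop}), so we assume that $f$ vanishes on $H_s$.

\medskip\noindent{\em Step 2. After pinning $T_i$, the function $f$ is a homomorphism.}
Let $t$ extend $s$ by values on $T_i$, with $R_t\neq\emptyset$. The induction hypothesis applies to $t$ and the restrictions of the $W'_T$ to $R_t$. Choose $c\in H_t$ and put $h(x)=f(w(x,c,\dots,c))$, which vanishes on $H_t$. We claim that
\begin{equation}\label{eq:add}
f(w(x_1,\dots,x_m))=h(x_1)+\dots+h(x_m)\qquad\text{for }x_1,\dots,x_m\in R_t.
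\end{equation}
We use induction on the number of arguments outside $H_t$. If there are none, both sides are $0$. Otherwise let $x_j\notin H_t$, and consider the function
$$x\mapsto f(w(x_1,\dots,x_{j-1},x,x_{j+1},\dots,x_m))-f(w(c,\dots,c,x,c,\dots,c)).$$
It lies in $W'$ by (\ref{eq:drop}), and its second term is $h(x)$ since $w$ is a WNU. On $H_t$ it equals $\sum_{l\neq j}h(x_l)$, by the inner induction. By the outer induction it has this value on all of $R_t$, which proves (\ref{eq:add}).

Taking all arguments equal gives $f=mh=h$ on $R_t$. So $f$ is a homomorphism on $R_t$, and it is zero there by (\ref{eq:hom}). The sets $R_t$ cover $R_s$, and the claim follows.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{proof}

Consider an instance with domains $D_v$. An {\em axiom} is a function $\prod_vD_v\to\Z_p$ that depends only on the scope of one constraint and vanishes on the relation of that constraint. A {\em $p$-refutation of degree $k$} is an identity
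$$1=\sum_if_ig_i$$
in which the $f_i$ are axioms and all $f_i,g_i$ have degree at most $k$. This is a Nullstellensatz refutation in the sense of~\cite{BIKPP}. It shows that there is no solution, and it remains valid when the domains are made smaller. From now on $k$ is the constant of Lemma~\ref{le:palg} below, which depends only on $d$.

An instance is {\em 1-consistent} if all its relations are subdirect.

\begin{defi}
A box $D$ is {\em $0$-stable} for $\cP$ if $\cP\cap D$ is 1-consistent and has no $p$-refutation of degree $k$ for any $p\in\Pi$. It is {\em $(t+1)$-stable} if it is $0$-stable and each $D_v$ is generated by those $a$ for which $D$ contains a $t$-stable box $D'$ with $D'_v=\{a\}$.
\end{defi}

By induction on $t$, a $(t+1)$-stable box is $t$-stable. The algorithm looks for a stable box.

\begin{tabbing}
{\bf Algorithm} {\tt Solve}$(\cP)$\\
{\em Step 1}\quad\= {\bf set} $D_v:=A$ for every variable $v$\\
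{\em Step 2}\> {\bf return} {\tt Stable}$(2d^2,D)$
\end{tabbing}

The call {\tt Stable}$(t,D)$ decides whether $D$ contains a $t$-stable box, in polynomial time for fixed $t$ (Section~\ref{stable}). A solution, viewed as a box of singletons, is $t$-stable for every $t$. Conversely, by Lemma~\ref{le:complete}, a $2d^2$-stable box contains a solution. These three facts prove Theorem~\ref{th:main}.

The rest of the section establishes them. Procedure {\tt Stable} calls {\tt Refute}, which in turn calls {\tt Represent}, and we describe them from the bottom up. We make no attempt to keep the exponent of the running time small.

\subsection{Procedure {\tt Represent}}

The input is a propagator for a subalgebra $R$ of $A^n$ and a prime $p\in\Pi$. The output is a representation of $R$ of order $K=(d^k+1)k$.

\begin{tabbing}
{\bf Procedure} {\tt Represent}$(R,p)$\\
{\em Step 1}\qquad\= {\bf set} $G:=\emptyset$\\
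{\em Step 2}\> {\bf for each} pin $s$ with $|s|\leq K+1$ and $R_s\neq\emptyset$, add a tuple of $R_s$ to $G$\\
{\em Step 3}\> {\bf for each} pin $s$ with $|s|\leq K$ and $R_s\neq\emptyset$ {\bf do}\\
{\em Step 3.1}\>\quad\= compute a localization $e$ over $G_s$, and choose $c\in e(G_s)$\\
{\em Step 3.2}\>\> {\bf for each} coordinate $i$ and each $b\in U_i$ {\bf do}\\
\>\>\quad {\bf if} some $y\in R_s$ begins with $c_1,\dots,c_{i-1},b$ {\bf then} add $e(y)$ to $G$\\
\>\> add $c$ to $G$\\
{\em Step 4}\> {\bf return} $G$
\end{tabbing}

Step 2 ensures (R1). In Step 3.2, the entries $c_1,\dots,c_{i-1},b$ are fixed by $e$. Hence $y$ exists exactly when $(i,b)\in\sig_ce(R_s)$, and then $e(y)$ witnesses this pair. This ensures (R2). There are polynomially many pins, every search is done with the propagator, and Step 3.1 takes polynomial time by Lemma~\ref{le:loc}.

\subsection{Procedure {\tt Refute}}

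The input is a box $D$ for which $\cP\cap D$ is 1-consistent. The procedure decides whether $\cP\cap D$ has a $p$-refutation of degree $k$ for some $p\in\Pi$.

Choose a reference value in each $D_v$. A {\em monomial} is a product of indicator functions $[x_v=a]$, with distinct variables $v$ and with $a$ different from the reference value. The monomials with at most $k$ factors form a basis of the functions of degree at most $k$. For a tuple $x$ on a scope, let $\ev(x)$ be the vector of values at $x$ of these monomials in the variables of that scope.

\begin{tabbing}
{\bf Procedure} {\tt Refute}$(D)$\\
{\em Step 1}\qquad\= {\bf for each} $p\in\Pi$ {\bf do}\\
{\em Step 1.1}\>\quad\= {\bf for each} constraint $(S,R)$ {\bf do}\\
\>\>\quad\= {\bf set} $G:={\tt Represent}(R\cap D,p)$\\
\>\>\> {\bf while} some $g\in w(G,\dots,G)$ has $\ev(g)\notin\operatorname{span}\ev(G)$, add $g$ to $G$\\
\>\>\> store a basis of the functions on $S$ of degree $\leq k$ that vanish on $G$\\
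{\em Step 1.2}\>\> {\bf if} $1$ is in the span of the products of a stored function\\
\>\>\> and a monomial of degree $\leq k$ {\bf then return yes}\\
{\em Step 2}\> {\bf return no}
\end{tabbing}

The vector $\ev(w(x_1,\dots,x_m))$ is a multilinear function of $\ev(x_1),\dots,\ev(x_m)$. So when the inner loop stops, the tuples $x$ with $\ev(x)\in\operatorname{span}\ev(G)$ form a subalgebra, which contains $\langle G\rangle$. By Lemma~\ref{le:gen}, the stored functions then span exactly the axioms of degree at most $k$ of the constraint. Thus Step 1.2 is correct. Each pass of the inner loop raises the dimension of a space of polynomial dimension, and everything else is linear algebra. So the procedure runs in polynomial time.

We now show that refutations alone decide the instances over $p$-algebras, whatever the arity of their constraints. We need two preparations.

\begin{lem}\label{le:struct}
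Let $(U,q)$ be a $p$-algebra.
\begin{itemize}
\item[(a)] The set $T(U)$ of its polynomials of weight $1$ is a transitive $p$-group.
\item[(b)] One can identify $U$ with $\Z_p^h$, for some $h$, so that the $i$th entry of $q(x_1,\dots,x_m)$ is the sum of the $i$th entries of the $x_j$ plus a function of their earlier entries. We call the entries {\em layers}.
\end{itemize}
\end{lem}

\begin{proof}
We first show that the size of every $p$-algebra $B$ is a power of $p$. Suppose $|B|>1$. Let $C$ be a maximal proper subalgebra, and take $c\in C$ and $b\notin C$. Every element of $B$ is $f(b)$ for a polynomial $f$ with constants in $C$.

Suppose that $f(b)=f'(b)$ for two such polynomials of weights $\alpha\neq\alpha'$. Put $\lambda_y(x)=q(x,y,c,\dots,c)$ and $N=p\cdot|B|!$, so that $\lambda_y^N$ is the identity. The polynomial
$$g(x)=\lambda_{f'(x)}^{N-1}\bigl(\lambda_{f(x)}(c)\bigr)$$
has constants in $C$ and weight $\alpha-\alpha'$. So it permutes both $B$ and $C$. But $g(b)=c$, a contradiction.

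Hence sending $f(b)$ to the weight of $f$ is a well-defined homomorphism $z:B\to\Z_p$. Its kernel is $C$, by maximality. The permutation $\lambda_b$ raises $z$ by $1$, so $|B|=p|C|$, and we conclude by induction.

(a) The set $T(U)$ consists of permutations and is closed under composition, so it is a group. It is also a subalgebra of the $p$-algebra $U^U$, so its order is a power of $p$. It is transitive because $y\mapsto q(x,y,x,\dots,x)$ is onto for each $x$.

(b) If $|U|>1$, take a central element $\tau\in T(U)$ of order $p$. By transitivity it has no fixed point. It commutes with the maps obtained from $q$ by fixing all arguments but one, so
$$q(\tau^{a_1}x_1,\dots,\tau^{a_m}x_m)=\tau^{a_1+\dots+a_m}q(x_1,\dots,x_m).$$
The orbits of $\tau$ thus form a congruence. Choosing a point in each orbit defines the last layer, and induction on the quotient gives the others.
\end{proof}

Let $U=\prod_vU_v$ be a product of $p$-algebras of size at most $d$. A map $\sigma:U\to U$ has {\em degree} at most $l$ if $f\circ\sigma$ has degree at most $l$ for every function $f$ of one coordinate. Exponents from $\Z_p$ are read as integers in $\{0,\dots,p-1\}$.

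\begin{lem}\label{le:sift}
Let $\gamma_1,\dots,\gamma_r\in\prod_vT(U_v)$. Let the map $\sigma:U\to U$ and the functions $u_1,\dots,u_r:U\to\Z_p$ have degree at most $l$. Then the map
$$\rho(x)=\gamma_1^{u_1(x)}\cdots\gamma_r^{u_r(x)}\,\sigma(x)$$
has degree at most $dl$. Moreover, for each function $f$ of one coordinate, $f\circ\rho-f\circ\sigma=\sum_iu_ig_i$ with all $g_i$ of degree at most $dl$.
\end{lem}

\begin{proof}
On the functions $U_v\to\Z_p$, put $\Delta_if=f\circ\gamma_i-f$. The binomial theorem gives
$$f\circ\rho=\sum_{0\leq a_1,\dots,a_r<p}\binom{u_1}{a_1}\cdots\binom{u_r}{a_r}\,\bigl(\Delta_r^{a_r}\cdots\Delta_1^{a_1}f\bigr)\circ\sigma.$$
A $p$-group acts on a vector space over $\Z_p$ by unitriangular matrices in a suitable basis. Here the dimension is at most $d$, so all terms with $\sum a_i\geq d$ vanish. For $1\leq a<p$, the expression $\binom ua$ is a polynomial in $u$ of degree $a$ that is divisible by $u$. Both assertions follow.
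\end{proof}

\begin{lem}\label{le:palg}
There is a constant $k$, depending only on $d$, with the following property. Suppose that the domains of an instance are $p$-algebras of size at most $d$, and its relations are closed under their operation $q$. If the instance has no solution, it has a $p$-refutation of degree $k$.
\end{lem}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $d$. Each domain has at most $h\leq\log_2d$ layers, and both inductions below have at most $h$ steps. We may assume that no relation is empty, as otherwise $1$ is an axiom.

\medskip\noindent{\em Step 1. One constraint.}
Let $(S,C)$ be a constraint. Let $C_t$ be the subalgebra of those tuples on $S$ that agree with a tuple of $C$ in the first $t$ layers of every coordinate. So $C_0$ is the whole product and $C_h=C$. We construct:
\begin{itemize}
\item maps $\rho_t$ of bounded degree with values in $C$, such that $\rho_t(x)$ agrees with $x$ in the first $t$ layers for all $x\in C_t$;
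\item vectors $\phi_t$ of functions of bounded degree, such that $\phi_t$ restricted to $C_t$ is a homomorphism with kernel $C_{t+1}$.
\end{itemize}
Let $\rho_0$ be constant, with value $c\in C$, and suppose $\rho_t$ is given. Write $u(x)$ for the vector of the $(t+1)$st layers of those coordinates that have one. Let $L$ be the set of differences $u(y)-u(y')$, where $y,y'\in C$ agree in the first $t$ layers. By Lemma~\ref{le:struct}(b), $L$ is a subalgebra containing $0$, hence a subspace. For such $y,y'$, and with $\lambda_y(x)=q(x,y,c,\dots,c)$, the permutation $\lambda_{y'}^{-1}\lambda_y$ preserves $C$, fixes the first $t$ layers, and adds $u(y)-u(y')$ to $u$.

Choose a basis $\ell_1,\dots,\ell_r$ of $L$ in reduced echelon form, with pivots $v_1,\dots,v_r$, and let $\gamma_i$ be such a permutation for $\ell_i$. Put $\delta(x)=u(x)-u(\rho_t(x))$ and
$$\rho_{t+1}(x)=\gamma_1^{\delta_{v_1}(x)}\cdots\gamma_r^{\delta_{v_r}(x)}\rho_t(x),\qquad \phi_t(x)=\delta(x)-\sum_i\delta_{v_i}(x)\ell_i.$$
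The degrees are bounded, by Lemma~\ref{le:sift}. For $x\in C_t$, the vector $\phi_t(x)$ is the reduction modulo $L$ of $u(x)-u(y)$, for any $y\in C$ that agrees with $x$ in the first $t$ layers. So $\phi_t$ is a homomorphism on $C_t$, and it vanishes on $C_{t+1}$. If $x\in C_t$ and $\phi_t(x)=0$, then $\rho_{t+1}(x)$ agrees with $x$ in $t+1$ layers. This gives both properties. Note that the entries of $\phi_t$ are axioms.

\medskip\noindent{\em Step 2. The whole instance.}
Write $f\equiv g$ if $f-g$ is a sum of products of an axiom and a function, all of bounded degree. Let $R_t$ be the solution set obtained when every relation $C$ is replaced by $C_t$. Suppose that we have a map $\sigma_t:U\to R_t$ of bounded degree with $f\circ\sigma_t\equiv f$ for all functions $f$ of one coordinate. Multiplying out, the same holds for all $f$ of bounded degree. For $t=0$ the identity is such a map.

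Let $\phi$ be the concatenation of the vectors $\phi_t$ of all constraints. It is a homomorphism on $R_t$ with kernel $R_{t+1}$, and $\phi(R_t)$ is an affine subspace.

If $0\notin\phi(R_t)$, then some linear combination $\psi$ of the entries of $\phi$ is identically $1$ on $R_t$. Then $1=\psi\circ\sigma_t\equiv\psi\equiv0$, which is the desired refutation.

Otherwise take $c\in R_{t+1}$. Choose $y_1,\dots,y_r\in R_t$ such that the $\phi(y_i)$ form a basis of $\phi(R_t)$ in reduced echelon form, with pivots $j_1,\dots,j_r$. The map $\gamma_i(x)=q(x,y_i,c,\dots,c)$ preserves $R_t$ and adds $\phi(y_i)$ to $\phi$. Put $u_i=-\phi_{j_i}\circ\sigma_t$ and $\sigma_{t+1}=\gamma_1^{u_1}\cdots\gamma_r^{u_r}\sigma_t$. This map has values in $R_{t+1}$. Since $u_i\equiv-\phi_{j_i}\equiv0$, Lemma~\ref{le:sift} shows that it has bounded degree and that $f\circ\sigma_{t+1}\equiv f\circ\sigma_t\equiv f$.

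As $R_h$ is empty, the first case occurs for some $t<h$.
\end{proof}

\subsection{Procedure {\tt Stable}}\label{stable}

The input is a number $t$ and a box $D$. We write $D[v{=}a]$ for $D$ with $D_v$ replaced by $\{a\}$. The procedure returns ``no'' as soon as some $D_v$ becomes empty.

\begin{tabbing}
{\bf Procedure} {\tt Stable}$(t,D)$\\
{\em Step 1}\qquad\= {\bf repeat} until $D$ no longer changes\\
{\em Step 1.1}\>\quad\= {\bf for each} constraint $(S,R)$ and $v\in S$, {\bf set} $D_v:=\pr_v(R\cap D)$\\
{\em Step 1.2}\>\> {\bf if} $t>0$ {\bf then for each} variable $v$\\
\>\>\quad {\bf set} $D_v:=\langle\{a\in D_v:{\tt Stable}(t-1,D[v{=}a])=\text{yes}\}\rangle$\\
{\em Step 2}\> {\bf if} {\tt Refute}$(D)=$ yes {\bf then return no else return yes}
\end{tabbing}

We check by induction on $t$ that the answer is ``yes'' exactly when $D$ contains a $t$-stable box. If the answer is ``yes'', the final box is $t$-stable. Conversely, a $t$-stable box $E\subseteq D$ stays inside $D$ throughout Step 1, and a refutation on the final box would restrict to one on $E$. The loop runs at most $d|V|+1$ times, with at most $d|V|$ recursive calls each time. So the running time is polynomial for fixed $t$.

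It remains to show that a sufficiently stable box contains a solution. For this we recall some notions from~\cite{Z20,Z24}. They concern instances whose domains $D_v$ are subalgebras of $A$ and whose relations are subalgebras of products of the domains.

A {\em path} is a sequence $v_1,C_1,v_2,\dots,C_{l-1},v_l$ with $v_i$ and $v_{i+1}$ in the scope of the constraint $C_i$. It {\em connects} $a_1$ to $a_l$ if there are values $a_2,\dots,a_{l-1}$ with $(a_i,a_{i+1})\in\pr_{v_i,v_{i+1}}C_i$ for all $i$. An instance is
\begin{itemize}
\item {\em cycle-consistent} if it is 1-consistent and every path from a variable $v$ to itself connects each $a\in D_v$ to $a$;
\item {\em linked} if, for each variable $v$ in a scope, any two elements of $D_v$ are connected by some path from $v$ to itself;
\item {\em fragmented} if its scopes can be split into two nonempty families with no variable in common;
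\item {\em irreducible} if every instance made of projections of its constraints is fragmented, or linked, or has a subdirect solution set.
\end{itemize}
A constraint is a {\em weakening} of a constraint $C$ if its scope is contained in that of $C$ and it is implied by $C$. The weakening is {\em strict} if it does not imply $C$. An instance is {\em crucial} if it has no solution, no constraint has a dummy variable, and replacing any one constraint by all its strict weakenings creates a solution. From any instance without solutions one obtains a crucial instance made of weakenings of its constraints, and this preserves cycle-consistency and irreducibility~\cite[Section 3]{Z20}.

An {\em expanded covering} of $\cP$ is an instance with a map $\pi$ from its variables to those of $\cP$ that preserves domains and satisfies the following. For each constraint, either $\pi$ is injective on the scope and turns the constraint into a weakening of a constraint of $\cP$, or $\pi$ is constant on the scope and the relation contains all constant tuples.

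A relation is {\em $\sigma$-saturated at $v$} if it is closed under replacing the entry at $v$ by a $\sigma$-related one. Let $\con(C,v)$ be the set of pairs $(x_v,y_v)$ such that $x,y\in C$ agree outside $v$. The relation $C$ is {\em rectangular} if it is $\con(C,v)$-saturated at each $v$. A congruence $\sigma$ of an algebra $B$ is {\em perfect linear} if two conditions hold:
\begin{itemize}
\item among the subalgebras of $B^2$ that properly contain $\sigma$ and are $\sigma$-saturated at both coordinates, there is a least one, $\sigma^*$;
\item for some $p\in\Pi$ there is a subalgebra $\zeta$ of $B^2\times\Z_p$ that projects onto $\sigma^*$, and each $(a,b,u)\in\zeta$ has $u=0$ exactly when $(a,b)\in\sigma$.
\end{itemize}

\begin{thm}[Zhuk~\cite{Z24}]\label{th:zhuk}
Every cycle-consistent, irreducible and crucial instance has a crucial expanded covering with a subinstance $\Upsilon$ such that:
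\begin{itemize}
\item[(a)] the solution set of $\Upsilon$ is not subdirect;
\item[(b)] every relation $C$ of $\Upsilon$ is rectangular, and $\con(C,v)$ is a perfect linear congruence for each $v$ in its scope.
\end{itemize}
\end{thm}

This is the main inductive theorem of~\cite[Section 3]{Z24}, applied to the reduction that leaves all domains unchanged; compare~\cite[Theorem 9.8]{Z20}. Its alternative (1b) asserts a subdirect solution set, which is impossible here. Its alternative (1c) gives the covering and a linked, connected $\Upsilon$ with (a). Part (b) is the lemma of the same section on cycle-consistent instances that are linked and connected. No bound on arities is involved.

The next two lemmas put this theorem in the form we need.

\begin{lem}\label{le:perfect}
If $\sigma$ is perfect linear, then $\sigma^*$ is a congruence, and there is a homomorphism $z:\sigma^*\to\Z_p$ with kernel $\sigma$ such that $z(a,c)=z(a,b)+z(b,c)$ whenever $a,b,c$ lie in one block of $\sigma^*$.
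\end{lem}

\begin{proof}
Saturate $\zeta$ under $\sigma$ in its first two coordinates. The values $u$ over a given pair form a proper subalgebra of $\Z_p$, hence a single point. So $\zeta$ is the graph of a homomorphism $z$ with kernel $\sigma$, and $z(a,b)$ depends only on the $\sigma$-blocks of $a$ and $b$. The relation $\sigma^*$ is symmetric because it is least.

Let $(a,b),(b,c)\in\sigma^*$ and write $x'=w(x,b,\dots,b)$. Applying $w$ to the pairs $(a,b),(b,c),(b,b),\dots,(b,b)$ gives $(a',c')\in\sigma^*$ and $z(a',c')=z(a,b)+z(b,c)$. If also $(a,c)\in\sigma^*$, then applying $w$ to $(a,c),(b,b),\dots,(b,b)$ gives $z(a',c')=z(a,c)$. So the identity holds whenever its three terms are defined.

The pairs $(x,y)$ with $z(x,u)=z(y,u)$ for some $u$ form a $\sigma$-saturated subalgebra containing $\sigma$. By the identity it contains no pair of $\sigma^*\setminus\sigma$, so it equals $\sigma$. The same holds with the two arguments of $z$ exchanged. Now $z(a',b)=z(a,b)$ and $z(b,c')=z(b,c)$, so $(a,a')$ and $(c,c')$ lie in $\sigma$. Hence $(a,c)\in\sigma^*$, and $\sigma^*$ is transitive.
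\end{proof}

Say that a relation has {\em index} at most $j$ if, at each variable $v$ of its scope, it is saturated under a congruence of $D_v$ with at most $j$ blocks. Every relation has index at most $d$, and passing to a smaller box does not raise the index.

\begin{lem}\label{le:obstr}
Let $\cP$ be a cycle-consistent irreducible instance with no solution, whose relations have index at most $j$. Then there are constraints $(S_i,B_i)$ of index at most $j-1$, and homomorphisms $z_i$ from $B_i$ to products of groups $\Z_p$ with $p\in\Pi$, such that:
\begin{itemize}
\item[(a)] each $(S_i,\ker z_i)$ is a weakening of a constraint of $\cP$;
\item[(b)] the set of common solutions of the constraints $(S_i,\ker z_i)$ is not subdirect.
\end{itemize}
\end{lem}

\begin{proof}
Weaken $\cP$ to a crucial instance and take $\Upsilon$ and $\pi$ from Theorem~\ref{th:zhuk}. Consider the constraints of $\Upsilon$ on whose scopes $\pi$ is injective, and rename their variables by $\pi$. They are weakenings of constraints of $\cP$. Composing a common solution of them with $\pi$ gives a solution of $\Upsilon$, so their solution set is not subdirect. It suffices to write each of them, say $(S,C)$, as a kernel.

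Put $\sigma_v=\con(C,v)$. As $C$ weakens a subdirect relation of index at most $j$, the congruence $\sigma_v$ has at most $j$ blocks. So $\sigma_v^*$ has at most $j-1$. Let $B$ be the saturation of $C$ under all the congruences $\sigma_v^*$. It is a subalgebra of index at most $j-1$.

Take $z_v:\sigma_v^*\to\Z_{p_v}$ from Lemma~\ref{le:perfect}. Call two tuples $x,y$ {\em close} if $(x_v,y_v)\in\sigma_v^*$ for all $v$, and in that case put $u(x,y)=(z_v(x_v,y_v))_v$. The vectors $u(x,y)$ with $x,y\in C$ close form a subalgebra $L$ of $\prod_v\Z_{p_v}$ containing $0$, that is, a subgroup. For $y\in B$ define $z(y)=u(x,y)+L$, where $x\in C$ is close to $y$. By the identity of Lemma~\ref{le:perfect} this does not depend on $x$. So $z$ is a homomorphism to $(\prod_v\Z_{p_v})/L$, and $C\subseteq\ker z$.

Fix $v\in S$, and let $C'$ be the saturation of $C$ under $\sigma_v^*$ at $v$ alone. Then $C'\neq C$, because $C$ is subdirect and $\sigma_v^*\neq\con(C,v)$. We claim that $C'\cap\ker z=C$. Let $y\in C'\cap\ker z$, and let $x\in C$ be close to $y$ and equal to it outside $v$. Then $u(x,y)=u(\bar x,\bar y)$ for some close $\bar x,\bar y\in C$. This vector is zero outside $v$, so by rectangularity we may take $\bar x$ and $\bar y$ equal outside $v$. Then $(\bar x_v,\bar y_v)\in\sigma_v$, so $u(x,y)=0$ and $y\in C$. This proves the claim.

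A relation of a crucial instance is not the intersection of two strictly larger subalgebras. Hence $\ker z=C$.
\end{proof}

We shall use one more observation. Let $\cP'$ consist of weakenings of constraints of $\cP\cap D$, possibly on fewer variables. Then every box inside $D$ that is $t$-stable for $\cP$ restricts to a $t$-stable box for $\cP'$. Indeed, 1-consistency passes to weakenings, every axiom of $\cP'$ is an axiom of $\cP$, and the rest is induction on $t$.

\begin{lem}\label{le:complete}
Let $1\leq\delta,j\leq d$ and $N=(\delta-1)d+j$. Let $D$ be a $2N$-stable box for $\cP$ with all $|D_v|\leq\delta$, and suppose that the relations of $\cP\cap D$ have index at most $j$. Then $\cP$ has a solution in $D$. In particular, every $2d^2$-stable box contains a solution.
\end{lem}

\begin{proof}
We use induction on $N$, for all instances at once. If $\delta=1$ or $j=1$, then 1-consistency makes every relation of $\cP\cap D$ full. So let $\delta,j\geq2$. Call $a\in D_v$ {\em good} if $D$ contains a $(2N-1)$-stable box $D'$ with $D'_v=\{a\}$. The good elements generate $D_v$.

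\medskip\noindent{\em Step 1. The instance $\cP\cap D$ is cycle-consistent.}
Take a path from $v$ to itself and a good $a\in D_v$, with its box $D'$. By 1-consistency we can follow the path from $a$ inside $D'$, and we must return to $a$. The elements that the path connects to themselves form a subalgebra, which is therefore all of $D_v$.

\medskip\noindent{\em Step 2. The instance $\cP\cap D$ is irreducible.}
Let $\cP'$ be made of projections of its constraints, and be neither fragmented nor linked. We may assume that each variable of $\cP'$ lies in a scope. Take a variable $v$ of $\cP'$ and a good $a\in D_v$, with its box $D'$.

For each variable $u$ of $\cP'$, every element of $D'_u$ is connected to $a$ by a path of $\cP'$ from $u$ to $v$. Suppose $D'_u=D_u$ for some $u$. Every value of every variable is connected to some element of $D_u$, hence to $a$, and so $\cP'$ is linked. This is excluded, so $|D'_u|\leq\delta-1$ for all $u$.

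The induction hypothesis applies to $\cP'$ and $D'$, with parameters $\delta-1$ and $d$. It gives a solution of $\cP'$ with value $a$ at $v$. The values of $v$ in solutions form a subalgebra, so the solution set of $\cP'$ is subdirect.

\medskip\noindent{\em Step 3. There is a solution.}
Suppose not, and apply Lemma~\ref{le:obstr} to $\cP\cap D$. For some variable $v_0$, the values taken by common solutions of the kernels do not exhaust $D_{v_0}$. They are closed under $w$, so they miss a good element $a$. Let $D'$ be its box.

Let $\cP^+$ be the instance with the constraints $(S_i,B_i)$, and let $Q$ be its set of solutions in $D'$. The box $D'$ is $(2N-1)$-stable for $\cP^+$. So each $D'_v$ is generated by elements $b$ for which $D'$ contains a $(2N-2)$-stable box with $v$-th entry $\{b\}$. The relations $B_i$ have index at most $j-1$, so by induction each of these boxes contains a solution of $\cP^+$. Hence $Q$ is subdirect in $D'$.

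The $z_i$ together give a homomorphism from $Q$ to a product of groups $\Z_p$. Its image is a coset, and it misses $0$ by the choice of $a$. A coset in a finite abelian group is the product of its primary components. So there is $p\in\Pi$ such that the $p$-components $z_i^p$ of the $z_i$ have no common zero in $Q$.

Let $e$ be a localization over $Q$, relative to $p$, and $U_v=e_v(D'_v)$. Consider the instance with domains $U_v$ and relations
$$C_i=\{y\in B_i\cap\textstyle\prod_{v\in S_i}U_v: z_i^p(y)=0\}.$$
By Lemma~\ref{le:loc}, $e$ maps $\ker z_i^p\cap D'$ into $C_i$. In particular $C_i$ is closed under $q=e\circ w$. This instance has no solution, since a solution would be a common zero of the $z_i^p$ in $Q$. By Lemma~\ref{le:palg} it has a $p$-refutation $1=\sum_lf_lg_l$ of degree $k$.

Compose this identity with $e$. Degrees do not grow, because $e$ acts coordinatewise. If $f_l$ is an axiom for $C_i$, then $f_l\circ e$ vanishes on $\ker z_i\cap D'$, and so it is an axiom of $\cP\cap D'$ by Lemma~\ref{le:obstr}(a). We obtain a $p$-refutation of degree $k$ of $\cP\cap D'$. This contradicts the stability of $D'$.
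\end{proof}

This completes the proof of Theorem~\ref{th:main}. Fixing the variables one at a time, and calling {\tt Stable} after each choice, also produces a solution when there is one. We close with the two remaining statements of Section 2.

\begin{proof}[Proof of Proposition~\ref{pr:lower}]
Since there is no WNU term operation, some subalgebra maps homomorphically onto an algebra on $\{0,1\}$ whose operations are projections (see~\cite[Section 1.2]{Z24}). For $X\subseteq\{0,1\}^n$, the preimage $R_X$ of $X$ is therefore in $\Gamma$. Let $\bar X$ be the complement of $X$. The instance $(R_X,R_{\bar X})$, with both constraints on the same variables, has no solution.

Suppose that the algorithm receives the same sequence of answers for two sets $X\neq Y$. Then it also receives this sequence on $(R_X,R_{\bar Y})$ and on $(R_Y,R_{\bar X})$, and rejects both. But one of them has a solution. So there are $2^{2^n}$ different sequences of answers. None is a prefix of another, and hence one has length at least $2^n$.
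\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:dich}]
The first assertion follows from Theorem~\ref{th:main}. The problem is always in NP, because a propagator tests membership.

Fix a prime $\ell>\max(d,2)$. A language on $A$ that is preserved by some WNU operation is preserved by one of arity $\ell$: apply~\cite{BK} to its core and compose with the retraction. There are finitely many operations of arity $\ell$. So if no WNU operation preserves $\Gamma$, the same is true of some finite $\Gamma_0\subseteq\Gamma$. Then $\csp(\Gamma_0)$ is NP-hard~\cite{BJK,MM}, and it reduces to our problem by fixing a code for each relation of $\Gamma_0$.
\end{proof}

\end{document}
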